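# Growth of gonality for abstract modular curves in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Cadoret and Tamagawa that the geometric gonality of the abstract modular curves of level $\ell$ attached to a smooth proper family over a curve tends to infinity with $\ell$. The proof works in every characteristic and gives a lower bound $c\ell^\gamma$. We deduce a uniform adelic open image theorem over function fields of bounded gonality.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p\ge0$. The gonality of a connected curve is the least degree of a nonconstant rational function on it. A dominant map $Y\to Y'$ of degree $b$ gives [Po, Appendix A]
$$\operatorname{gon}Y'\le\operatorname{gon}Y\le b\operatorname{gon}Y'.\tag{1.1}$$

Let $X$ be a smooth connected curve over $k$, and let $\mathcal Y\to X$ be smooth and proper. Fix $i$. For a prime $\ell\ne p$, put $V_\ell=H^i(\mathcal Y_{\bar\eta},\mathbb F_\ell)$. Let $G_\ell$ be the image of $\pi_1(X)$ in $\mathrm{GL}(V_\ell)$, and let $G_\ell^+$ be the subgroup generated by its elements of order $\ell$.

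A subgroup $U\le G_\ell$ defines a connected cover $X_U\to X$. The abstract modular curves $X_1(\ell)$ and $X_0(\ell)$ are the disjoint unions of the $X_U$ for $U$ the stabilizer of a nonzero vector and of a line, respectively. Their gonality is the least gonality of a component.

Cadoret and Tamagawa [CT16] conjectured that these gonalities tend to infinity, subject to a necessary condition that excludes constant pieces:

> **(I)** For every open subgroup $\Pi'\subset\pi_1(X)$, one has $V_\ell^{\Pi'}=0$ for all large $\ell$.

### Previous results

- In characteristic $0$, gonality growth comes from the method of Ellenberg, Hall and Kowalski [EHK]; see also [CT19]. It uses expander graphs and the analytic Li–Yau inequality. It does not pass to characteristic $p$, since gonality can drop under specialization.
- In characteristic $p$, Poonen [Po] treated the classical modular curves, and Cadoret [Ca] treated full level structures. Cadoret and Tamagawa [CT16] proved that the arithmetic gonality of $X_1(\ell)$ tends to infinity, and obtained partial results on geometric gonality. The recent account in [JSX] records no later progress.
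- Growth of the *genus* is known in every characteristic: see [CT19] for level $\ell$, [CT12] and [Am] for $\ell$-adic towers, and [Gu] for monodromy groups of Lie type of bounded rank.
- Uniform boundedness of torsion on abelian varieties over function fields is now known in characteristic $0$ [LY, GG]. In characteristic $p$, [GG] treats elliptic curves.

### New results

**Theorem A.** *There are $c,\gamma>0$ such that $\operatorname{gon}X_U\ge c\ell^\gamma$ for all $\ell\ne p$ and all $U\le G_\ell$ not containing $G_\ell^+$. The gonalities of $X_0(\ell)$ and $X_1(\ell)$ tend to infinity if and only if* (I) *holds, and they then grow at least like a power of $\ell$.*

**Theorem B.** *Let $\Pi$ be the image of $\pi_1(X)$ in $\prod_{\ell\ne p}\mathrm{GL}(H^*(\mathcal Y_{\bar\eta},\mathbb Z_\ell)/\mathrm{tors})$. For every $d$, only finitely many open subgroups $U\subset\Pi$ have $\operatorname{gon}X_U\le d$. In particular, for nonconstant maps $B\to X$ from smooth curves of gonality at most $d$, the image of $\pi_1(B)$ has bounded index in $\Pi$.*

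**Corollary C.** *Let $\mathcal A\to X$ be an abelian scheme whose geometric generic fibre has no nonzero isogeny factor defined over $k$. For a nonconstant map $B\to X$, let $A/k(B)$ be the generic fibre of the pullback.*

1. *The prime-to-$p$ torsion of $A(k(B))$ is bounded in terms of $\mathcal A$ and $\operatorname{gon}B$.*
2. *If $A$ has a rational subgroup of prime order $\ell\neq p$, then $\ell\le c_1(\operatorname{gon}B)^{c_2}$, where $c_1,c_2$ depend only on $\mathcal A$.*

Theorem A comes from a bound that depends neither on the base curve nor on the ramification.

**Theorem D.** *Given $p$ and $s$, there are $c,\gamma>0$ with the following property. Let a finite group $G$ act faithfully on a curve $C/k$, and let $H$ be a proper subgroup.*

1. *If $G\subset\mathrm{GL}_s(\mathbb F_\ell)$, with $\ell\ne p$, is perfect and generated by elements of order $\ell$, then $\operatorname{gon}(C/H)\ge c\ell^\gamma$.*
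2. *If $G$ is simple of Lie type of rank at most $s$ over a field $\mathbb F_q$ of characteristic different from $p$, then $\operatorname{gon}(C/H)\ge cq^\gamma$.*

Call a finite group **$r$-moderate** if $p=0$, or if a Sylow $p$-subgroup has an abelian subgroup of index at most $r$ generated by at most $r$ elements. The main work is the following criterion.

**Theorem E.** *Given $p$, integers $r,a\ge1$ and $\varepsilon>0$, there are $J,c,\gamma>0$ with the following property. Let $Y\to X$ be a separable cover of curves of degree $n$, with monodromy group $G\subset\operatorname{Sym}(\Omega)$, where $|\Omega|=n$. Assume:*

1. *$G$ is $r$-moderate and $|G|\le n^a$;*
2. *every $\sigma\ne1$ in $G$ fixes at most $n^{1-\varepsilon}$ points of $\Omega$;*
3. *$G$ has no abelian subgroup of index at most $J$.*

*Then every $f$ with $k(Y)=k(X)(f)$ has degree at least $cn^\gamma$ on $Y$.*

### Method and scope

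The starting point is the strategy of Ambrosi [Am], which extends [CT12]. One passes to the Galois closure, controls wild inertia because $\ell\ne p$, and shows that the genus is proportional to the degree. A fixed-point estimate then leads back to the original cover. Lemma 2.2 and hypothesis (2) play these roles here.

The new step turns genus into gonality. If the genus is proportional to the order of the group and some function has very small degree, the curve lies on an invariant variety of higher dimension and small degree. Slicing this variety gives a curve of the same kind with a much smaller group. The descent ends at a surface of Kodaira dimension at most $0$, whose automorphisms contradict (2).

The construction is in the spirit of Castelnuovo theory. Choosing a range of degrees in which the equations stabilize is a device from zero estimates and the polynomial method; compare [Wa].

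We do not compute $\gamma$. For a fixed base in characteristic $0$, [EHK] gives a nearly linear bound in the degree.

Our statements are geometric. We do not use the diophantine assertion [Am, Fact 1.4.2], which needs a non-isotriviality hypothesis. Indeed, for odd $q$ and squarefree $P\in\mathbb F_q[x]$, the curve $P(t)y^2=P(x)$ has an $\mathbb F_q(t)$-point with $x=t^{q^j}$ for every $j$.

## 2. Groups acting on curves and surfaces

In this section $\Gamma$ is a finite $r$-moderate group, all fields have characteristic $p$, and "bounded" means bounded in terms of $p$ and $r$. Subgroups and quotients of $\Gamma$ are $r$-moderate. Hence, if $p>0$,
$$\text{a subquotient of $\Gamma$ of exponent $p^b$ has order at most } rp^{br}.\tag{2.1}$$

**Lemma 2.1.** *If $\Gamma\subset\mathrm{PGL}_2(F)$, then either $|\Gamma|$ is bounded, or $\Gamma$ is cyclic of order $u$ or dihedral of order $2u$, with $u$ invertible in $F$. If $\Gamma$ acts faithfully on a curve of genus at most $1$ over $k$, it has an abelian subgroup of index at most $J=J(p,r)$.*

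*Proof.* The other groups in Dickson's list are $A_4$, $S_4$, $A_5$ and subgroups of $\mathrm{PGL}_2(\mathbb F_{p^b})$ containing an elementary abelian group of order $p^b$. These have bounded order by (2.1). In genus $1$, the translations have index at most $24$. ∎

A function field $L/F$ in one variable is *regular* if $L\otimes_F\bar F$ is a field. Its *genus* is the genus in the Riemann–Roch theorem over $F$, that is, the arithmetic genus of its regular projective model. For imperfect $F$ it can exceed the genus of $L\bar F$.

**Lemma 2.2.** *If $\Gamma$ acts faithfully and $F$-linearly on a regular function field $L/F$ of genus $g\ge2$, then $g\ge c_0|\Gamma|$, where $c_0=c_0(p,r)>0$.*

*Proof.* First suppose that $F$ is algebraically closed. The Riemann–Hurwitz formula reads
$$\lambda:=\frac{2g-2}{|\Gamma|}=2g(L^\Gamma)-2+\sum_x\frac{d_x}{e_x},$$
where $d_x$ is the different exponent and $e_x$ the ramification index. We may assume $\lambda<1/2$. Each branch point contributes at least $1/2$. So there are at most four branch points, and each has $d_x/e_x<3$.

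We claim that wild inertia is bounded. Let $I$ be an inertia group, with lower filtration $I_j$ and wild part $P=I_1\ne1$. Put $E=[I:P]$ and $q=rp^r$.

Let $j_1\ge1$ be the largest index with $I_{j_1}=P$. The group $I_{j_1}/I_{j_1+1}$ embeds in $(F,+)$. Its image is stable under multiplication by $\zeta^{j_1}$, where $\zeta$ is a primitive $E$-th root of unity [Se1, IV §2]. It has order at most $q$ by (2.1), so $j_1\ge E/q$.

Choose an abelian subgroup $P_0\subset P$ of index at most $r$, and let $p^b$ be its exponent. We may assume $b\ge1$. The upper jumps of $P_0$ are at least $j_1$. The upper jumps of a cyclic extension of degree $p^b$ of $F((t))$ satisfy $u_{i+1}\ge pu_i$ [Sch]. So the last upper jump $u$ of $P_0$ is at least $p^{b-1}j_1$.

Now $|P_0|u$ is the sum of the orders of the nontrivial groups $P_0\cap I_j$ with $j\ge1$. Therefore
$$3|P|E>d_x\ge\sum_{j\ge1}(|P_0\cap I_j|-1)\ge\tfrac12|P_0|u\ge\frac{|P|\,p^{b-1}E}{2rq}.$$
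Thus $b$ is bounded, and (2.1) bounds $|P|$. Let $Q$ be a bounded common multiple of the possible orders $|P|$, with $Q=1$ if $p=0$.

Let $t$ and $z$ be uniformizers upstairs and downstairs. The leading term of $dz$ is a multiple of $t^{d_x}dt$, and $dz$ is $I$-invariant. Hence $E$ divides $d_x+1$. It follows that
$$\lambda=\frac wQ-\sum_x\frac1{e_x},\qquad w\in\mathbb Z,$$
with at most four terms in the sum. Positive numbers of this form cannot tend to $0$: along a subsequence, $w$ and the number of terms would be constant and each $e_x$ nondecreasing. This proves the lemma for algebraically closed $F$.

In general we may assume that $F$ is separably closed. Let $C$ be the regular model, and let $\tilde C$ be the normalization of $C_{\bar F}$, of genus $\tilde g\le g$. The map $\tilde C\to C$ is an equivariant bijection.

If $\tilde g\ge2$, apply the first case.

If $\tilde g=1$, then $C_{\bar F}$ is singular. A subgroup of index at most $24$ acts freely on its points. So there are at least $|\Gamma|/24$ singular points, and $g\ge|\Gamma|/24$.

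If $\tilde g=0$, Lemma 2.1 reduces us to a cyclic group of order $u>1$ prime to $p$. It fixes two closed points of $C$, of total degree $v\ge2$, and acts freely elsewhere. The residue fields are purely inseparable over $F$, so ramification at these two points is total and tame. Thus
$$2g-2=u(2g'-2)+(u-1)v,$$
where $g'$ is the genus of the quotient. The case $(g',v)=(0,2)$ gives $g=0$. Every other case gives $2g-2\ge u-3$. ∎

Let $M/k$ be a function field in two variables. For nonconstant $f\in M$, let $k_f$ be the algebraic closure of $k(f)$ in $M$. Then $M/k_f$ is regular [Ba, Lemma 7.2].

**Lemma 2.3.** *Let $\Gamma$ act faithfully on $M/k$. Suppose that $M/k_{f_1}$ and $M/k_{f_2}$ have genus at most $1$ for two algebraically independent $f_1,f_2\in M$. Then $\Gamma$ has a subgroup $\Lambda$ of bounded index whose commutator subgroup $\Lambda'$ either has bounded order or is cyclic and central in $\Lambda$.*

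*Proof.* Choose a smooth projective model $S$ on which both fibrations are morphisms. Their general fibres $\Phi_1,\Phi_2$ are nef and satisfy $K_S\cdot\Phi_j\le0$. So every component of a pluricanonical divisor is contracted by the generically finite map $(f_1,f_2)$. Such divisors cannot cover $S$, and hence $\kappa(S)\le0$. The classification of surfaces leaves three cases.

*Kodaira dimension $0$.* Every finite group of birational automorphisms of $S$ has an abelian subgroup of absolutely bounded index [CS, Proposition 1.9].

*Rational surfaces.* For $p=0$ the same statement holds by [Se2, Theorem 5.3]. For $p>0$ there is an abelian subgroup of index at most an absolute constant times $|\Gamma_p|^3$, where $\Gamma_p$ is a Sylow $p$-subgroup [CS, Theorem 1.6]. The exponent of $\Gamma_p$ is at most $p^2$ [Do, Theorem 1], so (2.1) bounds $|\Gamma_p|$.

*Ruled surfaces, $M=k(B)(t)$ with $g(B)\ge1$.* One of the $\Phi_j$ dominates $B$, so $g(B)=1$. The group $\Gamma$ preserves $k(B)$. Let $K\subset\mathrm{PGL}_2(k(B))$ be the kernel of its action on $B$. Let $\Gamma_1$ be the subgroup acting on $B$ by translations. It has index at most $24$, and $\Gamma_1'\subset K$. If $|K|$ is bounded, take $\Lambda=\Gamma_1$.

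Otherwise, Lemma 2.1 gives a cyclic characteristic subgroup $\langle\sigma\rangle\subset K$ that is its own centralizer in $K$ and has order invertible in $k$. The invariant $\operatorname{tr}^2/\det$ of $\sigma$ equals $\zeta+\zeta^{-1}+2$, where $\zeta$ is a root of unity of the same order as $\sigma$. It lies in $k$, so conjugation by $\Gamma$ preserves it. Hence $\Gamma$ conjugates $\sigma$ only to $\sigma^{\pm1}$. Take $\Lambda=C_{\Gamma_1}(\sigma)$. Then $\Lambda'\subset\Lambda\cap K=\langle\sigma\rangle$. ∎

## 3. Hilbert functions

For a reduced closed subset $Z\subset\mathbb A^m_k$, let $h_Z(\nu)$ be the dimension of the space of restrictions to $Z$ of polynomials of degree at most $\nu$. The following bounds are due to Chardin [Ch] and Chardin–Philippon [CP]. We include proofs valid in every characteristic.

**Lemma 3.1.** *Let $Z$ have pure dimension $e\ge1$ and degree $D$.*

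1. *If $Z$ is irreducible, then $h_Z(\nu)\le D\binom{\nu+e}{e}$.*
2. *If $Z$ is a union of irreducible components of the zero set of some polynomials of degree at most $N$, then $h_Z(\nu+mN)\ge D\binom{\nu+e}{e}$ for all $\nu\ge0$.*

*Proof.* Choose general linear coordinates $t_1,\dots,t_e,x_1,\dots,x_c$, where $c=m-e$. The projection $t\colon Z\to\mathbb A^e$ is generically étale of degree $D$ and extends to a finite map of projective closures.

(1) The norm to $k[t]$ of a polynomial of degree at most $\nu$ has degree at most $\nu D$. If the polynomial vanishes to order greater than $\nu$ at all $D$ points of an étale fibre, its norm vanishes to order greater than $\nu D$, and so is zero. Each of the $D$ points imposes at most $\binom{\nu+e}{e}$ conditions.

(2) We may assume $c\ge1$. Over $K=\overline{k(t)}$, the generic fibre of $Z$ consists of $D$ distinct points of $\mathbb A_K^c$. They are isolated zeros of the given polynomials. Fix one of them, $\xi$. Choose linear combinations $P_1,\dots,P_c$ of the polynomials that have $\xi$ as an isolated zero. Write
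$$P_i(x)-P_i(y)=\sum_jP_{ij}(x,y)(x_j-y_j),\qquad\Delta=\det(P_{ij}),$$
with $\deg P_{ij}\le N-1$.

Let $R$ be the local ring of $K[x]/(P_1,\dots,P_c)$ at $\xi$. By Wiebe's theorem, $\Delta(x,\xi)$ generates the socle of this complete intersection [BH, §2.3], so it is nonzero. If $\xi'\ne\xi$ is another of the $D$ points, Cramer's rule gives $(x_j-\xi'_j)\Delta(x,\xi')=0$ in $R$ for all $j$. Some $x_j-\xi_j'$ is a unit, so $\Delta(x,\xi')=0$ in $R$.

Choose a linear form $\mu$ on $R$ with $\mu(\Delta(x,\xi))=1$. The polynomial $y\mapsto\mu(\Delta(x,y))$ has degree at most $mN$. It equals $1$ at $\xi$ and $0$ at the other points.

Hence some $D$ monomials in $x$ of degree at most $mN$ are linearly independent on the generic fibre. Their products with the monomials in $t$ of degree at most $\nu$ are linearly independent on $Z$. ∎

## 4. From a curve to a surface

In §§4–5 we work with a sequence of pairs $(G,\Omega)$ satisfying hypotheses (1) and (2) of Theorem E, with $p,r,a,\varepsilon$ fixed and $n=|\Omega|\to\infty$. All objects depend on the index of the sequence, which we suppress. We pass freely to subsequences.

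We write $u\lesssim v$ for $u\le n^{o(1)}v$. These estimates are uniform in the elements of $\Omega$.

**Definition.** A *small system* consists of the following data for each index:

- a subgroup $\Gamma\subset G$;
- a regular function field $L/F$ in one variable, of characteristic $p$, with a faithful $F$-linear action of $\Gamma$;
- elements $(f_\omega)_{\omega\in\Omega}$ that generate $L$ over $F$ and satisfy $\sigma f_\omega=f_{\sigma\omega}$ for $\sigma\in\Gamma$.

We require
$$\delta:=\max_\omega\deg f_\omega\lesssim|\Gamma|/n.$$
Here $\deg f=[L:F(f)]$, and constants have degree $0$. The $f_\omega$ need not be distinct.

A nonconstant $f_\omega$ is fixed by the stabilizer $\Gamma_\omega$. Therefore
$$|\Gamma_\omega|\le\deg f_\omega\lesssim|\Gamma|/n\quad\text{if $f_\omega$ is nonconstant; in particular }|\Gamma|\gtrsim n.\tag{4.1}$$

**Proposition 4.1.** *Suppose that a small system has genus $g\ge2$. Then there are a function field $M/\bar F$ in two variables with a faithful action of $\Gamma$, and generators $(\tilde f_\omega)_{\omega\in\Omega}$ with $\sigma\tilde f_\omega=\tilde f_{\sigma\omega}$, such that:*

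1. *$\tilde f_\omega$ is constant whenever $f_\omega$ is constant;*
2. *$[M:\bar F(\tilde f_\alpha,\tilde f_\beta)]\lesssim|\Gamma|/n^2$ whenever $\tilde f_\alpha,\tilde f_\beta$ are algebraically independent.*

*Proof.* **Step 1: coordinates.** Consider lists $x_1=f_{\omega_1},\dots,x_m=f_{\omega_m}$ whose $2^m$ squarefree monomials are linearly independent over $F$. These monomials lie in the Riemann–Roch space of $\sum_i(x_i)_\infty$, so $2^m\le m\delta+1$. Choose such a list with $m$ maximal. Since $\delta\lesssim n^{a-1}$, we have $1\le m\lesssim1$.

Adjoining any $f_\omega$ to the list produces a linear relation. Hence
$$f_\omega=P_\omega(x)/Q_\omega(x),\qquad Q_\omega(x)\ne0,$$
for polynomials $P_\omega,Q_\omega$ of degree at most $m$. For $\omega=\omega_i$, take $P_\omega$ to be the $i$-th coordinate and $Q_\omega=1$. For constant $f_\omega$, take $P_\omega$ constant and $Q_\omega=1$.

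In particular $L=F(x)$. Let $C\subset\mathbb A^m_{\bar F}$ be the integral curve with coordinate ring $F[x]\otimes_F\bar F$. Its degree is the degree of the divisor $\max_i(x_i)_\infty$, so
$$\deg C\le m\delta\lesssim|\Gamma|/n.$$
The Riemann–Roch theorem over $F$ gives
$$h_C(\nu)\le\nu\deg C+1\ \text{ for all }\nu,\qquad h_C(\nu)\le\nu\deg C+1-g\ \text{ for large }\nu.\tag{4.2}$$

**Step 2: a larger variety.** Let $W_N$ be the zero set of all polynomials of degree at most $N$ that vanish on $C$. Then
$$C\subset Z\subset W_N\quad\Longrightarrow\quad h_Z(N)=h_C(N).\tag{4.3}$$
Let $e(N)$ be the largest dimension of a component of $W_N$ containing $C$. It is nonincreasing in $N$.

For $N\ge\sqrt n$ and large $n$, we have $e(N)\le2a+1$. Otherwise $2a+2$ coordinates would be algebraically independent on such a component. Then (4.2) and (4.3) would give $N^{2a+2}/(2a+2)!\le Nn^a+1$, which is false.

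If $e(N)=1$, then $C$ is a component of $W_N$. Lemma 3.1(2) and (4.2) give, for large $\nu$,
$$(\nu+1)\deg C\le(\nu+mN)\deg C+1-g,$$
so $g\le mN\deg C$. Thus $e(N)\ge2$ for $N\le N_*:=g/(2m\deg C)$. Lemma 2.2 gives the essential estimate
$$N_*\gtrsim n.$$

Put $T=(4a+4)m^2$, so that $T\lesssim1$. Consider the $2a+1$ numbers $\lfloor N_*T^{-4a}\rfloor T^{2j}$ for $0\le j\le2a$. At each of them, $e(\cdot)$ lies in $\{2,\dots,2a+1\}$. Hence there is $N\gtrsim n$ with
$$e(N)=e(T^2N)=:e,\qquad2\le e\le2a+1.$$

Choose an $e$-dimensional component $Z$ of $W_{T^2N}$ containing $C$. Every irreducible $e$-dimensional closed subset of $W_N$ containing $C$ is a component of $W_N$. So Lemma 3.1(2) applies to $Z$ and gives
$$\deg Z\binom{N+e}{e}\le h_Z((m+1)N)=h_C((m+1)N)\le(m+1)N\deg C+1.$$
Therefore
$$\deg Z\lesssim|\Gamma|/n^e.\tag{4.4}$$

We claim that $Z$ is the only irreducible $e$-dimensional closed subset of $W_{TN}$ containing $C$. Suppose that $Z_1\ne Z_2$ are two such subsets, with $\deg Z_1\le\deg Z_2$. By (4.3) and both parts of Lemma 3.1,
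$$2\deg Z_1\binom{(T-m)N+e}{e}\le h_{Z_1\cup Z_2}(TN)=h_{Z_1}(TN)\le\deg Z_1\binom{TN+e}{e}.$$
The ratio of the first binomial coefficient to the second is at least $(1-m/T)^e>1/2$. This contradiction proves the claim.

**Step 3: the action extends to $Z$.** Put $R_\omega=P_\omega/Q_\omega$. For $\sigma\in\Gamma$, define the rational map
$$\phi_\sigma=(R_{\sigma\omega_1},\dots,R_{\sigma\omega_m})\colon\mathbb A^m\dashrightarrow\mathbb A^m.$$
It is defined at the generic point of $C$ and maps $C$ birationally to itself. For every polynomial $P$, we have $(P\circ\phi_\sigma)|_C=\sigma(P|_C)$.

The map $\phi_\sigma$ has the common denominator $\prod_iQ_{\sigma\omega_i}$, which is nonzero on $C$. This denominator and the corresponding numerators have degree at most $m^2$.

Suppose that $P$ has degree at most $TN$ and vanishes on $C$. The numerator of $P\circ\phi_\sigma$ has degree at most $m^2TN\le T^2N$ and vanishes on $C$. It therefore vanishes on $Z$. Thus
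$$C\subset\overline{\phi_\sigma(Z)}\subset W_{TN}.$$

Next, the identity
$$R_\omega\circ\phi_\sigma=R_{\sigma\omega}\tag{4.5}$$
holds on $C$. After clearing denominators, which are nonzero on $C$, it has degree at most $m^3+m\le T^2N$. So it also holds on $Z$.

Taking $\omega=\sigma^{-1}\omega_i$ in (4.5) recovers every coordinate function. Hence $\phi_\sigma|_Z$ is birational onto its image, and this image has dimension $e$. By the uniqueness in Step 2, $\overline{\phi_\sigma(Z)}=Z$.

By (4.5), $\Gamma$ acts on $\bar F(Z)$ with $\sigma R_\omega=R_{\sigma\omega}$. The action is faithful because $R_\omega|_C=f_\omega$.

**Step 4: cutting down to a surface.** Let $\bar Z\subset(\mathbb P^1)^\Omega$ be the closure of the image of $Z$ under $(R_\omega)_\omega$. It is birational to $Z$, and $\Gamma$ acts on it by permuting coordinates. Let $D_\omega$ be the pullback of $\mathcal O(1)$ from the factor $\omega$.

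Pass to a normal projective model that dominates both $\bar Z$ and the closure of $Z$ in $\mathbb P^m$. Let $\mathcal H$ be the hyperplane class of $\mathbb P^m$. On this model $\mathcal H$ and the $D_\omega$ are nef, and each $m\mathcal H-D_\omega$ is effective. Replacing one factor at a time gives
$$D_{\alpha_1}\cdots D_{\alpha_e}\cdot\bar Z\le m^e\deg Z\qquad\text{for all }\alpha_1,\dots,\alpha_e\in\Omega.\tag{4.6}$$

The symmetrization map $\pi\colon\bar Z\to\operatorname{Sym}^n\mathbb P^1=\mathbb P^n$ is finite and $\Gamma$-invariant, and $\pi^*\mathcal O(1)=\sum_\omega D_\omega$. Let $S$ be the reduced preimage of a general linear subspace of codimension $e-2$.

By Bertini's theorem [Jo, Théorème 6.10], $S$ is an irreducible surface. It is $\Gamma$-stable. Being general, it is not contained in the fixed locus of any $\sigma\ne1$, nor in the polar locus of any coordinate.

Put $M=\bar F(S)$, and let the $\tilde f_\omega$ be the coordinate functions. Property (1) holds by construction. If $\tilde f_\alpha,\tilde f_\beta$ are algebraically independent, then (4.6) and (4.4) give
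$$[M:\bar F(\tilde f_\alpha,\tilde f_\beta)]=D_\alpha D_\beta\cdot S\le D_\alpha D_\beta\Big(\sum_\omega D_\omega\Big)^{e-2}\cdot\bar Z\le n^{e-2}m^e\deg Z\lesssim\frac{|\Gamma|}{n^2}.\qquad∎$$

**Lemma 4.2.** *In Proposition 4.1, let $\tilde f_\alpha$ be nonconstant. Let $F_\alpha$ be the algebraic closure of $\bar F(\tilde f_\alpha)$ in $M$, and let $\Gamma^{(\alpha)}$ be the kernel of the action of $\Gamma_\alpha$ on $F_\alpha$. Then $\Gamma^{(\alpha)}$, $M/F_\alpha$ and $(\tilde f_\omega)$ form a small system, and*
$$n\lesssim|\Gamma^{(\alpha)}|\le|\Gamma_\alpha|\lesssim|\Gamma|/n.\tag{4.7}$$

*Proof.* The extension $M/F_\alpha$ is regular, as recalled before Lemma 2.3. We have
$$[F_\alpha:\bar F(\tilde f_\alpha)]\ge[\Gamma_\alpha:\Gamma^{(\alpha)}],\qquad|\Gamma|\le n|\Gamma_\alpha|.$$
So for $\tilde f_\beta\notin F_\alpha$,
$$[M:F_\alpha(\tilde f_\beta)]=\frac{[M:\bar F(\tilde f_\alpha,\tilde f_\beta)]}{[F_\alpha:\bar F(\tilde f_\alpha)]}\lesssim\frac{|\Gamma|}{n^2}\cdot\frac{|\Gamma^{(\alpha)}|}{|\Gamma_\alpha|}\le\frac{|\Gamma^{(\alpha)}|}{n}.$$
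This proves that the new system is small. The first inequality in (4.7) is (4.1) for the new system. The last is (4.1) for the old system, in which $f_\alpha$ is nonconstant by Proposition 4.1(1). ∎

## 5. Proof of Theorem E

Take $J$ from Lemma 2.1. If no $c$ and $\gamma$ exist, then choosing counterexamples for $c=\gamma=1/j$ gives a sequence of covers with $n\to\infty$ and $\deg f\lesssim1$.

**The first small system.** Let $(f_\omega)_{\omega\in\Omega}$ be the $n$ distinct conjugates of $f$ in the Galois closure, and put $L=k(f_\omega:\omega\in\Omega)$. Then $G$ acts faithfully on $L$. Each $f_\omega$ has degree $(\deg f)|G|/n$ on the Galois closure, and at most that degree in $L$. So we have a small system with $\Gamma=G$. Its genus is at least $2$ by hypothesis (3) and Lemma 2.1.

**Descent.** Apply Proposition 4.1. Suppose that, along a subsequence, some $M/F_\alpha$ has genus at least $2$. Then replace the small system by the one in Lemma 4.2, and repeat.

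After $j$ replacements, (4.7) gives $n\lesssim|\Gamma|\lesssim n^{a-j}$. So the process stops after fewer than $a$ replacements.

We arrive at $\Gamma$ and $M$ such that $M/F_\alpha$ has genus at most $1$ for every nonconstant $\tilde f_\alpha$. Two of the $\tilde f_\alpha$ are algebraically independent, since these elements generate $M$. Let $\Lambda\subset\Gamma$ be the subgroup given by Lemma 2.3.

**The contradiction.** Fix $\alpha$ with $\tilde f_\alpha$ nonconstant. Since $\Lambda$ has bounded index, (4.7) gives
$$|\Lambda_\alpha|\gtrsim n,\qquad[\Lambda:\Lambda_\alpha]\gtrsim n.$$

Let $1\ne x\in\Lambda_\alpha$. It fixes every point in the orbit of $\alpha$ under the centralizer $C_\Lambda(x)$. This orbit has at least $[\Lambda:\Lambda_\alpha]/[\Lambda:C_\Lambda(x)]$ points. Hypothesis (2) therefore gives
$$|\Lambda'|\ge[\Lambda:C_\Lambda(x)]\gtrsim n^\varepsilon.$$
For large $n$, it follows that $\Lambda_\alpha$ meets the centre of $\Lambda$ trivially. It also follows that $|\Lambda'|$ is unbounded, so $\Lambda'$ is cyclic and central. Hence $\Lambda_\alpha\cap\Lambda'=1$, and $\Lambda_\alpha$ is abelian.

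Let $K=C_\Lambda(\Lambda_\alpha)$. It contains $\Lambda_\alpha\times\Lambda'$. The commutator pairing embeds $\Lambda_\alpha$ in $\operatorname{Hom}(\Lambda/K,\Lambda')$. This group has order at most $[\Lambda:K]$, because $\Lambda'$ is cyclic. Thus
$$n\ge[\Lambda:\Lambda_\alpha]=[\Lambda:K]\,[K:\Lambda_\alpha]\ge|\Lambda_\alpha|\,|\Lambda'|\gtrsim n^{1+\varepsilon}.$$
This is impossible. ∎

## 6. Proofs of Theorems D and A

We use two results on finite groups.

**Larsen–Pink** [LP, Theorem 0.2]. A subgroup $G\subset\mathrm{GL}_s(\mathbb F_\ell)$ has normal subgroups $G_3\subset G_2\subset G_1$ such that:

- $[G:G_1]$ is bounded in terms of $s$;
- $G_1/G_2$ is a product of simple groups of Lie type in characteristic $\ell$;
- $G_2/G_3$ is abelian of order prime to $\ell$;
- $G_3$ is an $\ell$-group.

**Fixed points.** For large $q$, in any primitive action of a simple group of Lie type over $\mathbb F_q$,
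$$\text{a nontrivial element fixes a proportion at most $q^{-1/3}$ of the points.}\tag{6.1}$$
Liebeck and Saxl [LS, Theorem 1] give the bound $4/(3q)$, apart from $\mathrm{PSL}_2(q)$ and finitely many groups.

For $\mathrm{PSL}_2(q)$ acting on the projective line, the proportion is at most $2/(q+1)$. By Dickson's list, the other maximal subgroups $H$ have order at most $q^{3/2}$ for large $q$. Nontrivial conjugacy classes have at least $q(q-1)/2$ elements. So the proportion $|x^G\cap H|/|x^G|$ is $O(q^{-1/2})$.

### Proof of Theorem D

By decreasing $c$, we may assume that $\ell$, respectively $q$, is large. By (1.1), we may assume that $H$ is maximal. Put $Y=C/H$ and $n=[G:H]$. Let $\bar G$ be the primitive permutation group induced on $G/H$.

A nonconstant function on $Y$ either generates $k(Y)$ over $k(C/G)$, or lies in $k(C/G)$ and has degree at least $n$. So it suffices to check the hypotheses of Theorem E for $\bar G$, and to bound $n$ below by a power of $\ell$ or $q$.

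In both cases $G$ is a linear group of bounded dimension $s'$ in characteristic different from $p$. Its $p$-subgroups are monomial over the algebraic closure. Hence $G$ and $\bar G$ are $s'!$-moderate.

*Case (2).* The order of $G$ is at most a bounded power of $q$. By (6.1), every proper subgroup has index at least $q^{1/3}$. All three hypotheses follow from these facts and (6.1).

*Case (1).* Since $G$ is generated by elements of order $\ell$, no quotient of $G$ has a proper subgroup of index less than $\ell$. Thus
$$\ell\le n\le|\bar G|\le\ell^{s^2}.$$
This gives hypothesis (1). It also gives hypothesis (3), because $\bar G$ is nonabelian. For hypothesis (2), it suffices to show that nontrivial elements fix a proportion at most $\ell^{-1/3}$ of the points.

In the Larsen–Pink filtration we have $G_1=G$. We claim that $G_2/G_3$ is central in $G/G_3$. By the Schur–Zassenhaus theorem and the Frattini argument, $G_2=G_3\rtimes D$ and $G=G_3N_G(D)$, where $D$ is abelian of order prime to $\ell$. The normalizer permutes the at most $s$ characters of $D$ occurring in $\bar{\mathbb F}_\ell^s$. So $[N_G(D):C_G(D)]\le s!<\ell$. Hence $G=G_3C_G(D)$, which proves the claim.

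If $G_3$ has nontrivial image in $\bar G$, then $\bar G$ has a nontrivial abelian normal $\ell$-subgroup, which acts regularly.

Otherwise the image of $G_2$ is central in a nonabelian primitive group, and so is trivial. Then $\bar G$ is a product of simple groups of Lie type in characteristic $\ell$. If there is one factor, (6.1) applies. If there are several, each is transitive and has a transitive centralizer, so each acts regularly.

It remains to treat a regular normal subgroup $R$ that is either an $\ell$-group or a quotient of $G$. If $x\ne1$ has a fixed point, its fixed points correspond to the elements of the proper subgroup $C_R(x)$. This subgroup has index at least $\ell$ in $R$. ∎

### Proof of Theorem A

The dimensions of the $V_\ell$ are bounded. There is a connected finite étale Galois cover $X'\to X$ such that, for large $\ell$, the image of $\pi_1(X')$ in $G_\ell$ is perfect and generated by elements of order $\ell$. These results, due to Gabber and Orgogozo and to Cadoret–Tamagawa respectively, are recorded in [CHT, Facts 3.1 and 3.4].

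For large $\ell$, this image equals $G_\ell^+$. Let $C$ be the Galois cover with group $G_\ell$. If $U\not\supset G_\ell^+$, Theorem D applies to $C/(U\cap G_\ell^+)$. This curve maps to $X_U$ with degree at most $\deg(X'/X)$. The lower bound follows from (1.1), after decreasing $c$ to cover small $\ell$.

If $G_\ell^+$ stabilizes a line, it fixes the line pointwise. Under (I) this does not happen for large $\ell$. So the bound applies to every component of $X_0(\ell)$ and $X_1(\ell)$.

If (I) fails, one fixed cover of $X$ dominates a component of each of these curves for infinitely many $\ell$. Their gonalities then do not tend to infinity. ∎

## 7. Proofs of Theorem B and Corollary C

We use the genus theorem of [Am, Theorem 1.4.3], which for $p=0$ is [CT12, Theorem 3.4]. Let $\ell\ne p$, and let $\Sigma\subset\mathrm{GL}_s(\mathbb Z_\ell)$ be a continuous quotient of the fundamental group of a curve over $k$, with perfect Lie algebra. Let $D\subset\Sigma$ be a closed subgroup that is not open. Then the covers attached to the open subgroups containing $D$ have unbounded genus.

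The next lemma is proved in [CT13] for $p=0$, and [Am] reports its extension to $p>0$. We give a short proof by a form of Tamagawa's descent argument.

**Lemma 7.1.** *If such a group $\Sigma$ is a quotient of $\pi_1(X)$, then only finitely many open $U\subset\Sigma$ have $\operatorname{gon}X_U\le d$.*

*Proof.* By (1.1), we may replace $\Sigma$ by an open pro-$\ell$ subgroup and enlarge $d$. Suppose that there are infinitely many such $U$. The set of these subgroups is closed under enlargement, and $\Sigma$ has finitely many open subgroups of each index. König's lemma gives an infinite chain $U_0\supset U_1\supset\cdots$ of them, each normal of index $\ell$ in the previous one. Put $K_j=k(X_{U_j})$.

Let $b\le d$ be least such that, for some $g_0$, infinitely many $K_j$ have a subfield over $k$ of index $b$ and genus at most $g_0$. Fix this $g_0$, and call such subfields *good*. By minimality, there is $j_0$ such that no $K_j$ with $j\ge j_0$ has a subfield of index less than $b$ and genus at most $2bg_0+b^2$.

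By Castelnuovo's inequality, the compositum of two distinct good subfields would be such a subfield. So for $j\ge j_0$ there is at most one good subfield $F_j\subset K_j$. The extension $K_j/F_j$ is separable, since otherwise $F_j^{1/p}$ would have the same genus and smaller index.

Suppose that $j>j_0$ and that $F_j$ exists. It is stable under $\operatorname{Gal}(K_j/K_{j-1})$. It is not contained in $K_{j-1}$, where it would have index less than $b$. Hence $F_j\cap K_{j-1}$ is good in $K_{j-1}$.

It follows that the $F_j$ exist for all $j\ge j_0$ and form a tower with $K_j=F_j\otimes_{F_{j_0}}K_{j_0}$. This tower is unramified outside a finite set of places of $F_{j_0}$.

The Galois group of the Galois closure of the tower has an open subgroup that is a quotient of $U_{j_0}$. It is therefore a compact $\ell$-adic Lie group with perfect Lie algebra. Like every compact $\ell$-adic Lie group, it embeds in some $\mathrm{GL}_{s'}(\mathbb Z_\ell)$. The genus theorem now contradicts $g(F_j)\le g_0$. ∎

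### Proof of Theorem B

By (1.1), we may replace $X$ by a finite étale cover. Let $\Pi_\ell\subset\mathrm{GL}_s(\mathbb Z_\ell)$ be the projections of $\Pi$. From now on, let $G_\ell$ denote the reduction of $\Pi_\ell$ modulo $\ell$.

By [CHT, Theorems 1.1 and 1.2, Facts 3.1, 3.3 and 3.4], we may assume the following.

- The Zariski closure $\mathbf G_\ell$ of $\Pi_\ell$ is connected and semisimple. In particular, $\Pi_\ell$ has perfect Lie algebra.
- For large $\ell$, the group $G_\ell$ is perfect and generated by elements of order $\ell$.
- For large $\ell$, the preimage of $\Pi_\ell$ in $\mathbf G_\ell^{\rm sc}(\mathbb Q_\ell)$ is $\mathfrak G(\mathbb Z_\ell)$, for a simply connected semisimple group scheme $\mathfrak G/\mathbb Z_\ell$.

We first record a standard consequence.

> $(*)$ For large $\ell$, no proper closed subgroup of $\Pi_\ell$ surjects onto $G_\ell$.

The cokernel of $\mathfrak G(\mathbb Z_\ell)\to\Pi_\ell$ is abelian of bounded exponent. It is trivial for large $\ell$, since $\Pi_\ell$ is an extension of a perfect group by a pro-$\ell$ group.

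The kernel of $\mathfrak G(\mathbb Z_\ell)\to G_\ell$ is prosolvable, so its image in the perfect group $\mathfrak G(\mathbb F_\ell)$ is central. Hence a closed subgroup of $\mathfrak G(\mathbb Z_\ell)$ that surjects onto $G_\ell$ also surjects onto $\mathfrak G(\mathbb F_\ell)$. For large $\ell$, such a subgroup is all of $\mathfrak G(\mathbb Z_\ell)$ [Va, Theorem 1.3]. This proves $(*)$.

Now let $U\subset\Pi$ be open with $\operatorname{gon}X_U\le d$, and let $U_\ell$ be its projections. By Theorem D and $(*)$, there is $\ell_0$, independent of $U$, such that $U_\ell=\Pi_\ell$ for $\ell>\ell_0$. By Lemma 7.1, there are finitely many possibilities for $U_\ell$ when $\ell\le\ell_0$.

After enlarging $\ell_0$, we claim that $U$ contains the factor $\Pi_\ell$ for every $\ell>\ell_0$. If not, Goursat's lemma gives a simple quotient $S$ of $\Pi_\ell$ that is also a quotient of a closed subgroup of $\prod_{\ell'\ne\ell}\Pi_{\ell'}$.

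By $(*)$, $S$ is a quotient of $G_\ell$. By Larsen–Pink, it is of Lie type in characteristic $\ell$. It is also a composition factor of a subgroup of some $\mathrm{GL}_s(\mathbb F_{\ell'})$ with $\ell'\neq\ell$. Since $|S|\ge\ell$ is large, Larsen–Pink shows that $S$ is of Lie type in characteristic $\ell'$ too. Only finitely many simple groups are of Lie type in two characteristics, so the claim follows.

Thus $U=U'\times\prod_{\ell>\ell_0}\Pi_\ell$, with $U'\subset\prod_{\ell\le\ell_0}\Pi_\ell$. The intersection of $U'$ with $\prod_{\ell\le\ell_0}\ker(\Pi_\ell\to G_\ell)$ has bounded index in $U'$. It is pronilpotent, so it is the product of its projections. Each projection has bounded index in $U_\ell$, and hence in $\Pi_\ell$.

So $U'$ has bounded index in a fixed topologically finitely generated profinite group. This leaves finitely many possibilities for $U$.

Finally, if $U$ is the image of $\pi_1(B)$, then $B$ dominates $X_U$. The last assertion follows from (1.1). ∎

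### Proof of Corollary C

The Tate module $T_\ell\mathcal A$ is isomorphic to $H^{2g-1}(\mathcal A_{\bar\eta},\mathbb Z_\ell)$, where $g$ is the relative dimension. By the Lang–Néron theorem, $\mathcal A$ has finite torsion over every finite extension of $k(X)$. In particular (I) holds, and Theorem A gives (2).

The prime-to-$p$ torsion of $A(k(B))$ depends only on the image $U$ of $\pi_1(B)$ in $\Pi$. It is finite for each $U$. By Theorem B, only finitely many $U$ occur when $\operatorname{gon}B$ is bounded. This gives (1). ∎
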